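\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\tD}{\widetilde D}
\newcommand{\bD}{\overline D}
\newcommand{\ep}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\acr}[1]{(\text{across }#1)}
\newcommand{\arn}[1]{(\text{around }#1)}

\title{Subcritical Liouville first passage percolation\\ converges in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

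\begin{document}
\maketitle

\begin{abstract}
\emph{Liouville first passage percolation (LFPP)} on $\R^d$ weights Euclidean length by $e^{\xi h_n}$, where $h_n$ approximates a log-correlated Gaussian field. Ding, Gwynne and Zhuang proved that the rescaled metrics are tight in the subcritical phase and asked whether the limit is unique. We show that it is, in every dimension. The metrics converge in probability, and the limit is determined by the field, exactly scale covariant, and characterized by a short list of axioms. We also prove that LFPP on $\Z^d$ has the same scaling limit. In particular, LFPP for the planar discrete Gaussian free field converges to the $\gamma$-Liouville quantum gravity metric for every $\gamma\in(0,2)$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Fix $d\ge2$ and a smooth radial function $\mathfrak K\ge0$ on $\R^d$, supported in the ball of radius $\mathfrak r$, with $\int\mathfrak K^2=1$. Let $W$ be a white noise on $\R^d\times(0,\infty)$ and set
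\[
h_{m,n}(x):=\int_{2^{-n}}^{2^{-m}}\!\!\int_{\R^d}\mathfrak K\Big(\frac{y-x}{t}\Big)\,t^{-\frac{d+1}2}\,W(dy,dt),\qquad h_n:=h_{0,n}.
\]
The distribution $h=\lim_n h_n$ is a log-correlated Gaussian field. For $\xi>0$, the LFPP metric is
\[
D_n(x,y):=\inf_{P:x\to y}\int_0^1e^{\xi h_n(P(t))}|P'(t)|\,dt ,
\]
with the infimum over piecewise $C^1$ paths. We start from the following result of Ding, Gwynne and Zhuang.

\begin{thm}[\cite{DGZ}]\label{thm-dgz}
Let $\lambda_n$ be the median of the $D_n$-distance from $0$ to $(1,0,\dots,0)$ within $(-2,2)^d$. There is $Q=Q(\xi)$ with $\lambda_n=2^{-(1-\xi Q)n+o(n)}$. If $Q>\sqrt{2d}$, then the metrics $\lambda_n^{-1}D_n$ are tight for local uniform convergence on $\R^d\times\R^d$, and every subsequential limit is a metric inducing the Euclidean topology.
\end{thm}

The condition $Q>\sqrt{2d}$ defines the \emph{subcritical phase}. Let $\A:=(-4,4)^d\setminus[-1,1]^d$, and let $\mathfrak a_n$ be the median of the $D_n$-distance between the two boundary components of $\A$. Theorem~\ref{thm-dgz} gives $\mathfrak a_n\asymp\lambda_n$. For a length metric $D$, let $e^f\cdot D$ be the metric obtained by weighting $D$-length by $e^f$.

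\begin{thm}\label{thm-main}
Let $d\ge2$ and $Q(\xi)>\sqrt{2d}$. Then $\mathfrak a_n^{-1}D_n$ converges in probability, locally uniformly, to a length metric $D_h$ which is determined by $h$ and is covariant under Euclidean isometries. Moreover, for $r\in(0,1)$ write $h=h^{>r}+h^{<r}$ for the contributions of $t>r$ and $t<r$, so that $h^{<r}(r\cdot)$ has the law of $h$. Then a.s.
\begin{equation}\label{eqn-scaling}
(e^{-\xi h^{>r}}\cdot D_h)(rx,ry)=r^{\xi Q}D_{h^{<r}(r\cdot)}(x,y),\qquad\forall x,y\in\R^d .
\end{equation}
\end{thm}

The limit has an axiomatic description. A \emph{weak metric} is a random length metric which is local, stationary and tight across scales; see Definition~\ref{def-weak}. No rotational symmetry is assumed.

\begin{thm}\label{thm-unique}
Let $d\ge2$ and $\xi>0$. If $D$ and $\tD$ are weak metrics which are conditionally independent given $W$, then a.s.\ $\tD=cD$ for a deterministic $c>0$.
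\end{thm}

We now turn to the lattice. Let $\eta$ be the centered Gaussian field on $\Z^d$, modulo additive constant, with
\[
\operatorname{Var}(\eta(z)-\eta(w))=\frac1{|\mathbb S^{d-1}|}\int_{[-\pi,\pi]^d}\frac{|e^{ik\cdot z}-e^{ik\cdot w}|^2}{\mu(k)^{d/2}}\,dk,\qquad\mu(k):=\sum_{i=1}^d4\sin^2(k_i/2).
\]
This is the discrete Gaussian free field for $d=2$ and the membrane model for $d=4$. Let $\eta_n$ be its representative with average zero on $[-2^n,2^n]^d$, and set
\[
D^{\Z}_n(z,w):=\inf_{P:z\to w}\sum_{v\in P}e^{\xi\eta_n(v)},
\]
where $P$ ranges over nearest-neighbor paths in $\Z^d$. The continuum counterpart of $\eta_n$ is $h+\mathsf g$. Here $\mathsf g=h_{-\infty,0}$ is smooth and defined modulo a constant, which we choose so that $h+\mathsf g$ has average zero on $[-1,1]^d$.

\begin{thm}\label{thm-lattice}
Let $d\ge2$ and $Q(\xi)>\sqrt{2d}$. There are constants $\mathfrak b_n=2^{n\xi Q}n^{O(1)}$ and couplings of $\eta_n$ with $W$ such that
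\[
\mathfrak b_n^{-1}D_n^{\Z}(\lfloor2^nx\rfloor,\lfloor2^ny\rfloor)\longrightarrow(e^{\xi\mathsf g}\cdot D_h)(x,y)
\]
in probability, locally uniformly. For $d=2$ and every $\gamma\in(0,2)$, this holds with the $\gamma$-Liouville quantum gravity (LQG) metric as the limit, when $\xi=\gamma/d_\gamma$ and $d_\gamma$ is the dimension of that metric.
\end{thm}

\subsection{Background and significance}

In the plane, tightness of subcritical continuum LFPP was proved in~\cite{DDDF}, and uniqueness of the limit by Gwynne and Miller~\cite{GM}, building on~\cite{DFGPS}. Their argument relies on confluence of geodesics, whose proof is planar. Ding and Gwynne~\cite{DG-unique} gave a proof without confluence which also covers the critical and supercritical phases in the plane. It was adapted to long-range percolation in~\cite{DFH}.

For $d\ge3$, uniqueness is among the open problems of~\cite{DGZ}. Axiomatic properties of subsequential limits are studied in~\cite{CZ}, but to our knowledge convergence was not known for any $\xi>0$. Theorems~\ref{thm-main} and~\ref{thm-unique} settle the problem in the whole subcritical phase, and so provide a canonical analog of the LQG metric in each dimension. For the related problem of a diffusion in a log-correlated potential, a unique limit in all dimensions was recently obtained at weak disorder in~\cite{ABK}.

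As far as we know, Theorem~\ref{thm-lattice} is new even for $d=2$. There, discrete LFPP was known to have subsequential limits for small $\xi$~\cite{DD}, and to have the same distance exponent as continuum LFPP~\cite{Ang}. We do not treat $Q\le\sqrt{2d}$, boundary conditions, or covariance under inversions.

\subsection{Outline of the proof}

The starting point is an idea of Ding, Gwynne and Sep\'ulveda~\cite{DGS}, who proved that $Q>0$ in the plane. They observe that a crossing path must meet a certain barrier, and that around \emph{every} point of the barrier a fixed proportion of $K$ concentric annuli are good. The path therefore pays for order $K$ annuli rather than one. In Section~\ref{sec-good} we use all the level sets of a distance function as barriers at once. Consequently the good shells met by any path from $x$ to $y$, over $K$ scales, have total weight at least a constant times $K\,D(x,y)$. The factor $K$ exactly pays for averaging over the scales.

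In Section~\ref{sec-rigid} we compare a weak metric $D$ with a second metric $\tD$. As in~\cite{GM}, we take the optimal constants in $c_*D\le\tD\le C_*D$ and suppose that $c_*<C_*$. A \emph{shortcut} is a small path on which the ratio of the two metrics is below an intermediate value. If shortcuts are rare, then $c_*$ can be increased. If they are frequent, then in each good shell met by a $D$-geodesic, a Cameron--Martin shift of bounded cost steers the geodesic through a shortcut. By the weighted count above, shortcuts then save a fixed fraction of the length of the geodesic in expectation. A single shift barely changes macroscopic distances, so this remains true on the event that $\tD(x,y)$ is close to $C_*D(x,y)$. That event must therefore be null.

Steering geodesics with bump functions is due to~\cite{GM}, and comparing counts before and after a shift to~\cite{DG-unique}. First moment modification arguments go back to van den Berg and Kesten~\cite{BK}. What we add is that the weighted count yields a saving of constant order, which removes the need for confluence or for quantitative probability bounds.

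Section~\ref{sec-cont} deduces Theorems~\ref{thm-main} and~\ref{thm-unique}. The argument of Section~\ref{sec-rigid} allows $c_*=0$. In Section~\ref{sec-lattice} we use this, in an induction over scales, to obtain both tightness and convergence on the lattice.

\subsection{Notational conventions}

We write $r_j=2^{-j}$, $r_\infty=0$, and $\|\cdot\|$ for the sup norm. Neighborhoods and unqualified distances refer to this norm. The closed $r$-neighborhood of a point or set $F$ is $\B_r(F)$, and $\B_r=\B_r(0)$. Put
\[
\M:=\{2\le\|x\|\le3\},\qquad\M^+:=\{3/2\le\|x\|\le7/2\},\qquad\A_j(z):=z+r_j\A,\qquad\M_j(z):=z+r_j\M .
\]
A \emph{metric} is a length metric inducing the Euclidean topology, either on $\R^d$ or on a \emph{grid}, that is, the union of the edges of some $2^{-n}\Z^d$. For a grid, sets are intersected with it and points are moved to a nearest point of it. We write $\len(P;D)$ for length and $D(x,y;U)$ for the infimum over paths in $U$. The distance between the two boundary components of $\A_j(z)$ is $D\acr{\A_j(z)}$, and likewise for $\M_j(z)$. Finally,
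\[
D\arn{\A_j(z)}:=\sup_{x,y\in\M_j(z)}D(x,y;\A_j(z)).
\]
Constants may always depend on $d,\xi,\mathfrak K$. Probability spaces are complete.

\section{Good shells along a path}\label{sec-good}

The main estimate of this section is Lemma~\ref{lem-barrier}. We first describe the metrics to which it will be applied.

\subsection{Local metrics}

For a metric $D$ coupled with $W$, let $D^j:=e^{-\xi h_j}\cdot D$. Given $m\in\mathbb N\cup\{\infty\}$ and an open set $U$, let
\[
\mathcal N_j(U):=\{(y,t):0<t<r_j,\ y\in\B_{(\mathfrak r+1)(t\vee r_m)}(U)\}.
\]
This set contains all the noise which affects $h-h_j$ on $U$.

\begin{defn}\label{def-local}
A random metric $D$, on $\R^d$ or on a grid of mesh at most $r_m/10$, is \emph{local of depth $m$} if the following hold for finite indices $j,j_i\in[0,m]$.
\begin{itemize}
\item[(L1)] If the sets $\mathcal N_{j_i}(U_i)$ are disjoint, then the metrics $D^{j_i}(\cdot,\cdot;U_i)$ are conditionally independent given $W$, and the conditional law of the $i$th one depends only on $W|_{\mathcal N_{j_i}(U_i)}$.
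\item[(L2)] The law of $(W,D)$ is invariant under translations by $r_j\Z^d$.
\end{itemize}
\end{defn}

Two local metrics $D,\tD$ are always taken conditionally independent given $W$, and $m$ is then the smaller depth. Let $\F_j(U)$ be generated by $W|_{\mathcal N_j(U)}$, $D^j(\cdot,\cdot;U)$ and $\tD^j(\cdot,\cdot;U)$. These $\sigma$-algebras decrease in $j$, increase in $U$, and are independent when the corresponding sets $\mathcal N_j(U)$ are disjoint. Also $\F_j(\R^d)$ is independent of the noise with $t>r_j$. Hence, if $\psi$ is bounded with compact support in $\R^d\times(r_m,1)$ and
\[
g_\psi(x):=\iint\mathfrak K\Big(\frac{y-x}t\Big)t^{-\frac{d+1}2}\psi(y,t)\,dy\,dt,
\]
then the Cameron--Martin formula gives, for $\Phi\ge0$,
\begin{equation}\label{eqn-cm}
\E[\Phi(W,D,\tD)]=\E\Big[\Phi(W+\psi,\,e^{\xi g_\psi}\cdot D,\,e^{\xi g_\psi}\cdot\tD)\,e^{-\langle W,\psi\rangle-\frac12\langle\psi,\psi\rangle}\Big].
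\end{equation}

A \emph{modulus} is an increasing homeomorphism $\omega$ of $[0,\infty)$. A metric $D$ on $\R^d$ is \emph{$\omega$-regular} if
\[
\omega^{-1}(\|x-y\|)\le D(x,y;\A)\le\omega(\|x-y\|),\qquad\forall x,y\in\M^+ .
\]
For small $s$, if $\omega(\|x-y\|)<\omega^{-1}(s)$ then a nearly shortest path from $x$ to $y$ stays in $\B_s(x)$. Chaining such paths gives the following property.
\begin{itemize}
\item[(R)] Let $F$ be a compact connected subset of the interior of $\M^+$ and let $s>0$. Then $D(x,y;\B_s(F))$ is bounded, and tends to zero with $\|x-y\|$, uniformly over $x,y\in F$ and $\omega$-regular $D$.
\end{itemize}

\begin{defn}\label{def-weak}
A \emph{weak metric} is a local metric $D$ of infinite depth on $\R^d$ for which there are constants $\mathfrak c_j>0$ with the following property. For each $p>0$ there is a modulus $\omega$ such that, for every $j\ge0$, the metric $\mathfrak c_j^{-1}D^j(r_j\cdot,r_j\cdot)$ is $\omega$-regular with probability at least $1-p$.
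\end{defn}

For a weak metric, the events $\{D\acr{\A_0(z)}\ge c\}$, $z\in\Z^d$, have finite range of dependence and have probability close to $1$ for small $c$. By a Peierls argument, $D(0,\partial\B_R)\to\infty$ as $R\to\infty$. So $D$ is proper and has geodesics.

\subsection{The barrier estimate}

Versions of the next lemma for the planar free field appear in~\cite{MQ,GM-local,DGS}.

\begin{lem}\label{lem-good}
For $L\ge1$ and an integer $\ell\ge0$, there are $p=p(L,\ell)>0$ and $M=M(L)$ as follows. Let $\ell\le J\le LK$ and $J+K\le m$, and let $\J\subset[J,J+K)\cap\Z$ have at least $K/2$ elements. For $j\in\J$ and $z\in r_j\Z^d$, let $E_j(z)\in\F_{j-\ell}(\A_j(z))$ have probability at least $1-p$. Call $(j,z)$ \emph{good} if $E_j(z)$ occurs and $|\nabla h_{j-\ell}|\le M2^{j-\ell}$ on $\B_{4r_j}(z)$. Then for each bounded set $F$, with probability $1-O_F(2^{-K})$,
\begin{equation}\label{eqn-cover}
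\text{every $x\in F$ lies in $\B_{r_j/2}(z)$ for at least $K/4$ good pairs $(j,z)$.}
\end{equation}
\end{lem}

\begin{proof}
Fix $x$, and round it to a nearest point $z_j$ of $r_j\Z^d$. The shell $\A_j(z_j)$ lies at distances between $r_j/2$ and $5r_j$ from $x$. So there is $R=\ell+O(1)$ such that the sets $\mathcal N_{j-\ell}(\A_j(z_j))$ are disjoint for indices at least $R$ apart. The probability that $K/8$ or more of the events $E_j(z_j)$ fail is therefore at most $2^Kp^{K/(8R)}$.

The variables $X_a:=r_a\sup_{\B_{5r_a}(x)}|\nabla h_{a,a+1}|$ are i.i.d.\ with Gaussian tails, and
\[
\sum_{i<J+K}r_i\sup_{\B_{5r_i}(x)}|\nabla h_i|\le\sum_{i<J+K}\sum_{a<i}2^{a-i}X_a\le\sum_{a<J+K}X_a .
\]
So the gradient condition fails for $K/8$ or more indices with probability at most $\E[e^{X_0}]^{(L+1)K}e^{-MK/8}$. As $x$ ranges over $F$, the sequence $(z_j)_{j\in\J}$ takes $O_F(2^{d(L+1)K})$ values. Take $p$ small and $M$ large, and use a union bound.
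\end{proof}

For a path $P$ in $\R^d$ from $x$ to $y$, let $\G(P)$ be the set of good pairs $(j,z)$ such that $P$ hits $\B_{r_j}(z)$ and $x,y\notin\B_{4r_j}(z)$. Each pair is counted once, however often $P$ returns to it.

\begin{lem}\label{lem-barrier}
Suppose that \eqref{eqn-cover} holds with $F\supset\B_1(P)$, and let $U\supset\B_{6r_J}(P)$ be open. For any metric $D$, on $\R^d$ or on a grid of mesh at most $r_{J+K}/10$,
\[
\sum_{(j,z)\in\G(P)}D\arn{\A_j(z)}\ge\frac K4\,D\big(\B_{5r_J}(x),\B_{5r_J}(y);U\big).
\]
\end{lem}

\begin{proof}
Let $T$ be the distance on the right and let $f:=D(\B_{5r_J}(x),\cdot\,;U)$. Let $P'=P$, or in the grid case let $P'$ be a grid path following $P$ within distance $r_{J+K}/4$. For $t\in(0,T)$, let $w$ be the last point of $P'$ at which $f\le t$. Then $f(w)=t$, so $w$ is outside $\B_{5r_J}(x)\cup\B_{5r_J}(y)$.

Consider one of the at least $K/4$ good pairs with $w\in\B_{r_j/2}(z)$. It belongs to $\G(P)$. After $w$, the path $P'$ meets $\M_j(z)$ at a point where $f>t$. For each $t'>t$, the set $\{f<t'\}$ is connected and contains both $w$ and $\B_{5r_J}(x)$, so it also meets $\M_j(z)$. Hence $t$ lies in the interval $[\inf_{\M_j(z)}f,\ \sup_{\M_j(z)}f]$, whose length is at most $D\arn{\A_j(z)}$. Thus the intervals indexed by $\G(P)$ cover $(0,T)$ at least $K/4$ times. Integrate over $t$.
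\end{proof}

A first consequence is a comparison up to constants, in the spirit of~\cite{GM-local,DG-const}.

\begin{lem}\label{lem-compare}
In the setting of Lemma~\ref{lem-good} with $\ell=0$, suppose that for some $t>0$,
\[
\P\big[\tD^j\arn{\A_j(0)}\le t\,D^j\acr{\A_j(0)}\big]\ge1-p,\qquad\forall j\in\J .
\]
There is $C=C(L)$ such that, with probability $1-O_F(2^{-K})$, for every path $P$ in $F$ of finite $D$-length, with endpoints $x,y$, and every open $U\supset\B_{6r_J}(P)$,
\[
\tD\big(\B_{5r_J}(x),\B_{5r_J}(y);U\big)\le Ct\len(P;D).
\]
\end{lem}

\begin{proof}
Let $E_j(z)$ be the translates of the events in the hypothesis. For good pairs, the gradient bound gives $\tD\arn{\A_j(z)}\le Ct\,D\acr{\A_j(z)}$. The path $P$ crosses each shell indexed by $\G(P)$, and no point lies in more than $9^dK$ of these shells. Apply Lemma~\ref{lem-barrier} to $\tD$. The two factors of $K$ cancel.
\end{proof}

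\section{Metrics dominated by a weak metric}\label{sec-rigid}

\subsection{Setup and outline}

Let $D$ be a weak metric, and let $\tD_n$ be local metrics whose depths tend to $\infty$. We write $\tD_n\lesssim CD$ if, for every bounded connected open $U$ and compact $F\subset U$,
\[
\sup_{x,y\in F}\big(\tD_n(x,y;U)-CD(x,y;U)\big)_+\to0\quad\text{in probability}.
\]
We write $cD\lesssim\tD_n$ if $\sup_{x,y\in F}(cD(x,y)-\tD_n(x,y))_+\to0$ in probability for every compact $F$. All three of our theorems rest on the following statement.

\begin{prop}\label{prop-rigid}
Suppose that $\tD_n\lesssim CD$ for some $C<\infty$. Then every subsequence has a further subsequence along which $cD\lesssim\tD_n\lesssim cD$ for a deterministic $c\in[0,C]$. In particular, along it $\tD_n\to cD$ in probability, locally uniformly.
\end{prop}

The last assertion holds because $D$ is proper. The set $\M_j(z)$ is the union of the $2d$ \emph{slabs} $\M_j(z)\cap\{\pm(x_i-z_i)\ge2r_j\}$. A \emph{slab crossing} is a path in a slab which joins its two large faces. Every path across $\A_j(z)$ contains one. Given $\mathfrak m>0$ and $\ell\le j$, let $S^n_j(z)\in\F_{j-\ell}(\A_j(z))$ be the event that there is a \emph{shortcut}, meaning a slab crossing $\pi$ in $\M_j(z)$, with endpoints $u,v$, such that
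\[
\len(\pi;\tD_n^{j-\ell})\le\mathfrak m\,D^{j-\ell}(u,v;\A_j(z)).
\]
Pass to a subsequence along which $\P[S_j^n(0)]$ converges for all $j,\ell$ and rational $\mathfrak m$. Along it, let $c_*\le C_*$ be the optimal constants with $c_*D\lesssim\tD_n\lesssim C_*D$. Both are attained. Assume for a contradiction that $c_*<C_*$, and fix a rational $\mathfrak m$ and $\theta>1$ with
\[
c_*<\mathfrak m/\theta<\mathfrak m\theta^2<C_* .
\]
Let $p_0=p(1,0)$ and $M=M(1)$ be as in Lemma~\ref{lem-good}. Fix $\ell$ so large that the following hold.
\begin{itemize}
\item[(i)] If $|\nabla f|\le M2^{j-\ell}$ on $\B_{4r_j}$, then $\xi f$ has oscillation at most $\log\theta$ there.
\item[(ii)] For $0\le i\le j-\ell$, the oscillation of $\xi h_{i,j-\ell}$ on $\B_{4r_j}$ exceeds $\log\theta$ with probability at most $p_0/8$.
\end{itemize}
Condition (ii) can be met because the expected oscillation is $O(2^{-\ell})$. Let $p_1=p(1,\ell)$, and call $j$ \emph{rich} if $\lim_n\P[S_j^n(0)]\ge p_1/2$. The next two lemmas contradict the optimality of $c_*$ or of $C_*$, and so prove the proposition.

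\begin{lem}\label{lem-rare}
If for infinitely many $K$ at least half of the integers in $[K,2K)$ are not rich, then $(c_*+\delta)D\lesssim\tD_n$ for some $\delta>0$.
\end{lem}

\begin{lem}\label{lem-frequent}
If for infinitely many $K$ at least half of the integers in $[K,2K)$ are rich, then $\tD_n\lesssim(C_*-\delta)D$ for some $\delta>0$.
\end{lem}

In both proofs we split $r_j\Z^d$ into $9^d$ \emph{classes}, in each of which the cubes $\B_{4r_j}(z)$ are disjoint.

\subsection{Rare shortcuts}

\begin{proof}[Proof of Lemma~\ref{lem-rare}]
Let $\J$ be the set of integers in $[K,2K)$ which are not rich. Let $E_j(z)$ be the event that $S_j^n(z)$ fails and
\[
D^{j-\ell}\acr{\M_j(z)}\ge c_1D^{j-\ell}\arn{\A_j(z)}.
\]
Use Definition~\ref{def-weak} and the tightness of the oscillation of $h_{j-\ell,j}$ on $\A_j(z)$. They give $c_1>0$, independent of $K$, such that $\P[E_j(z)]\ge1-p_1$ for $j\in\J$ and large $n$. If $(j,z)$ is good, then by (i) every slab crossing $\pi$ in $\M_j(z)$ satisfies
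\[
\len(\pi;\tD_n)\ge\frac{\mathfrak m}\theta D(u,v;\A_j(z))\ge c_*D(u,v)+c_2D\arn{\A_j(z)},
\]
where $c_2=(\mathfrak m/\theta-c_*)c_1/\theta$.

Fix $R$, and let $P$ be a path in $\B_R$ from $x$ to $y$ of finite $\tD_n$-length. For fixed $j$ and a fixed class, the pairs $(j,z)\in\G(P)$ give disjoint slab crossings in $P$, whose number is bounded independently of $n$. Apply $c_*D\lesssim\tD_n$ to the remaining pieces of $P$ and use the triangle inequality. Then average over $j$ and the classes, and apply Lemma~\ref{lem-barrier}. With probability $1-O_R(2^{-K})$ we get, for all such $P$,
\[
\len(P;\tD_n)\ge c_*D(x,y)+\delta D\big(\B_{5r_K}(x),\B_{5r_K}(y)\big)-o_n(1),\qquad\delta:=\frac{c_2}{4\cdot9^d}.
\]
The error is uniform in $P$ and tends to zero in probability. Let $n\to\infty$ and then $K\to\infty$. A path which leaves $\B_R$ can be stopped at its exit. Since $D$ is proper, letting $R\to\infty$ completes the proof.
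\end{proof}

\subsection{Steering a geodesic}

Lemma~\ref{lem-frequent} needs the following deterministic statement.

\begin{lem}\label{lem-steer}
Fix a modulus $\omega$, a number $\ep>0$, an open set $V\subset\M$, and a closed box $R\subset V$ with a chosen pair of opposite faces. There is a finite family of pairs $(\psi,a)$, where $a\in(0,1)$, the function $\psi\le0$ is bounded with compact support in $\A\times(0,1)$, $g_\psi$ is supported in $\A$, and $e^{\xi g_\psi}\le a$ on $R$, with the following property.

Let $D$ be proper and $\omega$-regular. Let $x,y\notin\B_4$ be joined by a $D$-geodesic which hits $\B_1$, and let $u,v$ lie on the two chosen faces. Then for some pair in the family, with $D':=e^{\xi g_\psi}\cdot D$, every $D'$-geodesic from $x$ to $y$ has a segment in $V$ whose endpoints $u',v'$ satisfy
\begin{equation}\label{eqn-steer}
D'(u,u';\A)+D'(v,v';\A)\le\ep a,\qquad D'(u',v')\ge a\big(D(u,v;V)-\ep\big).
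\end{equation}
\end{lem}

\begin{proof}
Let $x',y'\in\partial\B_3$ be points of $\B_3$ which are $D$-closest to $x$ and $y$. Put $T:=D(x,x')+D(y,y')$ and $b:=\omega^{-1}(1)$. The geodesic crosses $\M$, so
\begin{equation}\label{eqn-gap}
D(x,y)\ge T+b .
\end{equation}
Hence $\|x'-y'\|\ge\omega^{-1}(b)$, and $(x',y',u,v)$ lies in a fixed compact set. It suffices to find, for each $(x_0,y_0,u_0,v_0)$ in this set, one pair which works for all nearby quadruples.

\medskip\noindent\textit{Step 1: choice of the shift.}
Take disjoint polygonal arcs $\alpha_0$ from $x_0$ to $u_0$ and $\alpha_1$ from $y_0$ to $v_0$ which, apart from their endpoints, lie in the interior of $\M\setminus R$. We choose parameters in the following order. Each condition on $\alpha_0,x_0,u_0$ is also imposed on $\alpha_1,y_0,v_0$.
\begin{itemize}
\item Take $\sigma\in(0,1/10)$ with $\omega(2\sigma)<b/2$, and with $D(w,w';V)\le\ep/2$ whenever $w\in R$ and $\|w-w'\|\le2\sigma$. This uses (R).
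\item Take $\tau\in(0,\sigma/2)$ with $\alpha_0\cup R\subset\B_{\sigma/2}(x_0)\cup\B_{3-2\tau}$, and set $b':=\min\{\omega^{-1}(\tau),b/2\}$.
\item Take $s<\tau$ such that $\omega(s)<b'/2$, $\B_{2s}(R)\subset V$, the tubes $T_i:=\B_s(\alpha_i)$ are more than $2s$ apart, and $T_0\cap\B_{2s}(R)\subset\B_\sigma(u_0)$.
\item By (R), points of $R$ are within $D$-distance $L$ of each other in $\B_{s/2}(R)$, for some constant $L$. Take $a<1$ with $a(L+\ep)<\min\{b'/2,\omega^{-1}(s)\}$.
\item Take $s'<s/4$ with $\omega(2s')\le\ep a/4$. By (R), points of $\B_{s-2s'}(\alpha_i)$ are within $D$-distance $L'$ of each other in $\B_{s-s'}(\alpha_i)$, for some constant $L'$.
\end{itemize}
Now take $g\le0$, supported in $T_0\cup T_1\cup\B_s(R)$, with
\[
e^{\xi g}\le\frac{\ep a}{4L'}\text{ on }\B_{s-s'}(\alpha_0\cup\alpha_1),\qquad e^{\xi g}\le a\text{ on }\B_{s/2}(R),\qquad e^{\xi g}\ge a\text{ off }T_0\cup T_1 .
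\]
We obtain such a $g$ by mollifying a step function with an average of small rescalings of $\mathfrak K/\!\int\mathfrak K$. It then has the form $g_\psi$.

Suppose that $x',y',u,v$ are within $s/2$ of $x_0,y_0,u_0,v_0$. Every point of $T_0$ is within $D'(\cdot,\cdot;\A)$-distance $\ep a/2$ of $u$, and likewise for $T_1$ and $v$. Since $D'(u,v)\le aL$,
\begin{equation}\label{eqn-cheap}
D'(w,w')\le a(L+\ep)\quad\text{for }w\in T_0,\ w'\in T_1,\qquad\text{and so}\qquad D'(x,y)<T+b'/2 .
\end{equation}

\medskip\noindent\textit{Step 2: a $D'$-geodesic meets both tubes.}
By \eqref{eqn-gap} and \eqref{eqn-cheap}, it meets $T_0\cup T_1\cup\B_s(R)$. Suppose that it misses $T_1$, and let $w,w'$ be its first and last points in $T_0\cup\B_s(R)$. Since $w\in\B_{3+s}$, we have $D(x,w)\ge D(x,x')-\omega(s)$. If $w'\in\B_{3-\tau}$, then $D(w',y)\ge D(y,y')+\omega^{-1}(\tau)$. Otherwise $\|w'-x'\|\le2\sigma$, and \eqref{eqn-gap} gives
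\[
D(w',y)\ge D(x,y)-D(x,x')-b/2\ge D(y,y')+b/2 .
\]
In both cases the geodesic has $D'$-length at least $T+b'-\omega(s)$, contrary to \eqref{eqn-cheap}. The same argument applies to $T_0$.

\medskip\noindent\textit{Step 3: the segment between the tubes.}
Take a segment of the geodesic, with endpoints $u'\in T_0$ and $v'\in T_1$, which otherwise avoids both tubes. The first bound in \eqref{eqn-steer} holds by Step 1. By \eqref{eqn-cheap}, the segment has $D'$-length less than $\omega^{-1}(s)$.

Suppose that it has a point at distance at least $2s$ from $R$, and let $w$ be the first such point. The endpoints are more than $2s$ apart, so a piece of the segment joins $w$ to $\partial\B_s(w)$ inside $\B_s(w)\subset\M^+$. On this piece $g=0$, so its length is at least $\omega^{-1}(s)$, which is impossible. The segment therefore lies in $\B_{2s}(R)\subset V$, and $\|u'-u\|,\|v'-v\|\le2\sigma$. Its $D'$-length is at least $aD(u',v';V)\ge a(D(u,v;V)-\ep)$.
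\end{proof}

\subsection{Frequent shortcuts}

\begin{proof}[Proof of Lemma~\ref{lem-frequent}]
\textit{Step 1: the good events.}
Choose $N$ with $(1-p_1/4)^{N/2}\le p_0/4$. Choose $q\ge\ell$ and $w_1,\dots,w_N\in r_q\Z^d$ such that the cubes $\B_{4r_q}(w_i)$ lie in the interior of $\M$ and are more than $2(\mathfrak r+1)r_{q-\ell}$ apart. Let $J=K-q$, and let $\J$ be the set of $j\in[J,J+K)$ for which $j+q$ is rich. For $j\in\J$ and $z\in r_j\Z^d$, put $z_i=z+r_jw_i$ and consider the following conditions.
\begin{itemize}
\item[(a)] For some $i$, the event $S^n_{j+q}(z_i)$ occurs and $\xi h_{j,j+q-\ell}$ has oscillation at most $\log\theta$ on $\B_{4r_{j+q}}(z_i)$.
\item[(b)] The metric $\mathfrak c_j^{-1}D^j(z+r_j\cdot,z+r_j\cdot)$ is $\omega_0$-regular.
\end{itemize}
By (ii) and Markov's inequality, the oscillation bound holds for at least half of the indices $i$ with probability at least $1-p_0/4$. For large $n$, the $N$ shortcut events have probability at least $p_1/4$, and they are independent of each other and of $h_{j,j+q-\ell}$. So (a) has probability at least $1-p_0/2$. Choose $\omega_0$ so that (b) has probability at least $1-p_0/4$.

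Set $\mathfrak s_j(z):=\mathfrak c_je^{\xi h_j(z)}$. Suppose that (a) and (b) hold and that $|\nabla h_j|\le M2^j$ on $\B_{4r_j}(z)$. Then $\mathfrak s_j(z)^{-1}D(z+r_j\cdot,z+r_j\cdot)$ is $\omega$-regular for a fixed modulus $\omega$. Moreover, by (i) and $q\ge\ell$, some $\M_{j+q}(z_i)$ contains a slab crossing $\pi$, from $u$ to $v$ say, with
\begin{equation}\label{eqn-shortcut}
\len(\pi;\tD_n)\le\mathfrak m\theta^2D(u,v;\A_{j+q}(z_i)).
\end{equation}

Define $\ep$ by $3C_*\ep=(C_*-\mathfrak m\theta^2)\,\omega^{-1}(r_q)$. Apply Lemma~\ref{lem-steer} to each slab of each $\M_q(w_i)$, with $V=\A_q(w_i)$, and let $\Psi$ be the union of the resulting families. For $(\psi,a)\in\Psi$ let
\[
\psi_{j,z}(y,t):=r_j^{-(d+1)/2}\psi\big((y-z)/r_j,\ t/r_j\big).
\]
This shift has the same $L^2$ norm as $\psi$. It adds $g_\psi((\cdot-z)/r_j)$ to the field and leaves $h_j$ unchanged. Let $E_j(z)$ be the event that (a) and (b) hold and $\langle W,\psi_{j,z}\rangle\le C_1$ for all members of $\Psi$. For a large constant $C_1$, Lemma~\ref{lem-good} applies to these events with $L=1$ and with $0$ in place of $\ell$. None of the constants chosen so far depends on $K$ or $n$.

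\medskip\noindent\textit{Step 2: savings along a geodesic.}
Fix a bounded connected open set $U$ and distinct $x,y\in U$. Write
\[
\Delta:=D(x,y),\qquad\Delta':=D(x,U^c),\qquad X_n:=\tD_n(x,y;U).
\]
Let $\kappa:=C_*\ep\min_\Psi a$. Let $H_j(z)$ be the event that every $D$-geodesic from $x$ to $y$ has a segment in $A=\A_j(z)$, with endpoints $u',v'$, such that for some $u,v\in A$,
\begin{equation}\label{eqn-saving}
C_*D(u',u;A)+\tD_n(u,v;A)+C_*D(v,v';A)\le C_*D(u',v')-\kappa\,\mathfrak s_j(z).
\end{equation}
The distance on the right of \eqref{eqn-shortcut} is at least $\omega^{-1}(r_q)\mathfrak s_j(z)$, and the shift of Lemma~\ref{lem-steer} multiplies the length of $\pi$ by at most $a$. So \eqref{eqn-steer}, \eqref{eqn-shortcut} and the choice of $\ep$ give the following.
\begin{itemize}
\item[($*$)] If $(j,z)\in\G(P)$ for some $D$-geodesic $P$ from $x$ to $y$, then $H_j(z)$ occurs after one of the shifts $\psi_{j,z}$.
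\end{itemize}
Define
\[
\Gamma:=\frac1K\sum_{j\in\J}\sum_{z\in r_j\Z^d}\mathfrak s_j(z)\mathbf 1_{H_j(z)} .
\]
For fixed $j$ and a fixed class, the segments in \eqref{eqn-saving} are disjoint. Hence $\kappa\Gamma\le9^dC_*\Delta$.

In the rest of the proof, $o(1)$ denotes a quantity tending to zero, in probability if it is random, as $n\to\infty$ and then $K\to\infty$. On $\{\Delta<\Delta'\}$, all geodesics from $x$ to $y$ lie in the compact set $Y:=\{D(x,\cdot)\le\Delta\}\subset U$. Follow one of them, replacing each segment from a given scale and class by the detour in \eqref{eqn-saving}. Apply $\tD_n\lesssim C_*D$ to all pieces except those from $u$ to $v$. The number of pieces is bounded for fixed $K$. Averaging over scales and classes gives
\begin{equation}\label{eqn-upper}
X_n\le C_*\Delta-9^{-d}\kappa\Gamma+o(1)\qquad\text{on }\{\Delta<\Delta'\}.
\end{equation}

\medskip\noindent\textit{Step 3: the savings are of constant order.}
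Let $\phi:\R^3\to[0,1]$ be Lipschitz, with compact support in $\{0<t_1<t_2\}$, and let $\Phi_n:=\phi(\Delta,\Delta',X_n)$. Fix $\beta>0$. Let $\Omega$ be the event that $\Delta<\Delta'$, that \eqref{eqn-cover} holds on $\B_1(U)$, and that for each $w\in Y$ the cube $\B_{6r_J}(w)$ lies in $U$ and has diameter at most $\beta$ for both $D$ and $\tD_n(\cdot,\cdot;U)$. Since $\tD_n\lesssim C_*D$, we have $\P[\{\Delta<\Delta'\}\setminus\Omega]=o(1)$.

Lowering a metric inside a cube decreases distances by at most the original diameter of the cube. So on $\Omega$, each shift in ($*$) changes $\Delta$, $\Delta'$ and $X_n$ by at most $\beta$, and changes $\Phi_n$ by at most $C_\phi\beta$. Apply \eqref{eqn-cm} to each shift and sum over $\Psi$. The density is bounded below on $E_j(z)$, so ($*$) gives
\[
\E\big[\mathfrak s_j(z)\mathbf 1_{H_j(z)}\Phi_n\big]\ge c_3\,\E\big[\mathfrak s_j(z)\mathbf 1_{\{(j,z)\in\G(P)\text{ for some geodesic }P\}}(\Phi_n-C_\phi\beta)_+\mathbf 1_\Omega\big].
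\]
For good pairs, $D\arn{\A_j(z)}\le\omega(6)\mathfrak s_j(z)$. We sum over $(j,z)$, divide by $K$, and apply Lemma~\ref{lem-barrier} to get
\[
\E[\Gamma\Phi_n]\ge c_4\,\E\big[(\Delta-2\beta)_+(\Phi_n-C_\phi\beta)_+\mathbf 1_\Omega\big].
\]
The constants $c_3,c_4>0$ do not depend on $K,n,\beta,\phi,x,y$ or $U$. The variables $\Delta,X_n,\Gamma$ are bounded where $\Phi_n\ne0$. Combine the last inequality with \eqref{eqn-upper}, and let $n\to\infty$, $K\to\infty$ and $\beta\to0$ in this order. With $\delta:=\min\{9^{-d}\kappa c_4,C_*/2\}$ we obtain
\begin{equation}\label{eqn-test}
\liminf_{n\to\infty}\E\big[\big((C_*-\delta)\Delta-X_n\big)\Phi_n\big]\ge0 .
\end{equation}

\medskip\noindent\textit{Step 4: conclusion.}
If the support of $\phi$ also lies in $\{t_3>(C_*-\delta)t_1\}$, then \eqref{eqn-test} forces $\E[\Phi_n]\to0$. Since $X_n$ is asymptotically tight,
\[
\big(X_n-(C_*-\delta)\Delta\big)_+\mathbf 1_{\{\Delta<\Delta'\}}\to0\quad\text{in probability}.
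\]
The distance $D(x,y;U)$ is the infimum of $\sum_iD(x_{i-1},x_i)$ over chains from $x$ to $y$ through rational points of $U$ with $D(x_{i-1},x_i)<D(x_{i-1},U^c)$. There are countably many chains, so $(X_n-(C_*-\delta)D(x,y;U))_+\to0$ in probability. The bound $\tD_n\lesssim C_*D$ makes this convergence uniform on compact subsets of $U$.
\end{proof}

\section{Proofs of Theorems~\ref{thm-main} and~\ref{thm-unique}}\label{sec-cont}

\begin{proof}[Proof of Theorem~\ref{thm-unique}]
Let $\mathfrak c_j$ and $\widetilde{\mathfrak c}_j$ be the scaling constants of $D$ and $\tD$. After exchanging the metrics if necessary, there are infinitely many $K$ such that $\widetilde{\mathfrak c}_j\le\mathfrak c_j$ for at least half of the $j\in[K,2K)$. For these $j$, the hypothesis of Lemma~\ref{lem-compare} holds with a fixed $t$. Letting $K\to\infty$ shows that a.s.\ $\tD\le CtD$, and the same bound follows for internal metrics. Proposition~\ref{prop-rigid}, applied to the constant sequence $\tD$, gives $\tD=cD$. Since $\tD$ is a metric, $c>0$.
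\end{proof}

To pass to limits we use a standard continuity property (compare~\cite{DFGPS}). For a bounded open set $V$, call $D(x,y)\wedge D(x,V^c)$ a \emph{truncation} of $D$. It determines, and is determined by, the lengths of paths in $V$.

\begin{lem}\label{lem-weyl}
Let $D'_n$ be metrics, on $\R^d$ or on grids of vanishing mesh, which converge locally uniformly to a metric $D$. Let $f_n\to f$ locally uniformly, with $f$ continuous. Then the truncations of $e^{f_n}\cdot D_n'$ converge uniformly to those of $e^f\cdot D$. If $e^f\cdot D$ is proper, then the metrics themselves converge locally uniformly.
\end{lem}

\begin{proof}
Cut a nearly optimal path for either weighted metric each time it moves a distance $\ep$. Each complete piece has length bounded below, so the number of pieces stays bounded as $n\to\infty$. Replace each piece by a nearly shortest path for the other unweighted metric. For large $n$, the replacements have diameter $o_\ep(1)$, so the weight is constant on them up to a factor $1+o_\ep(1)$. Let $n\to\infty$ and then $\ep\to0$. For the last assertion, take $V$ large.
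\end{proof}

\begin{lem}\label{lem-weak}
Let $Q>\sqrt{2d}$. If $(W,D)$ is a subsequential limit in law of $(W,\mathfrak a_n^{-1}D_n)$, then $D$ is a weak metric.
\end{lem}

\begin{proof}
By Theorem~\ref{thm-dgz} and Prokhorov's theorem, for each $p>0$ there is a modulus which bounds $\mathfrak a_n^{-1}D_n$ from above, and whose inverse bounds it from below, on $\B_5$ with probability at least $1-p$ for every $n$. These bounds pass to subsequential limits. By the chaining used for (R), they imply $\omega$-regularity of a length metric for some $\omega=\omega_p$. The Peierls argument following Definition~\ref{def-weak} applies uniformly in $n$. So $D$ is proper and has midpoints, and is thus a length metric.

For $j\le n$, lengths for $D_n^j$ in $U$ are determined by $W|_{\mathcal N_j(U)}$, with $m=\infty$. Condition (L1) says that the pairs $(W|_{\mathcal N_{j_i}(U_i)},D^{j_i}(\cdot,\cdot;U_i))$ and the remaining noise are independent. This passes to the limit by Lemma~\ref{lem-weyl}, and so does (L2).

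Finally, $D_n^j(r_j\cdot,r_j\cdot)$ has the law of $r_jD_{n-j}$. Both $\mathfrak a_n^{-1}D_n^j\acr{\A_j(0)}$ and $\mathfrak a_{n-j}^{-1}D_{n-j}\acr\A$ are tight in $(0,\infty)$. So along a further subsequence $r_j\mathfrak a_{n-j}/\mathfrak a_n\to\mathfrak c_j\in(0,\infty)$ for each $j$. Then $\mathfrak c_j^{-1}D^j(r_j\cdot,r_j\cdot)$ is itself a subsequential limit in law, and so is $\omega_p$-regular with probability at least $1-p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
\textit{Step 1: convergence.}
Let $D$ be a subsequential limit. Then $1$ is a median of $D\acr\A$. By \eqref{eqn-cm}, with $g_\psi$ constant on $\B_4$, the law of $D\acr\A$ charges every interval in $(0,\infty)$. So this median is unique. By Theorem~\ref{thm-unique}, any two subsequential limits, sampled conditionally independently given $W$, are a.s.\ equal. There is therefore only one limit, and it is a function of $W$. Convergence in law jointly with $W$ to a function of $W$ implies convergence in probability. Covariance under isometries is inherited from $D_n$.

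\medskip\noindent\textit{Step 2: the limit is determined by $h$.}
Let $\mathcal H_m$ be the closed Gaussian space spanned by $\{h_n(x):n\ge m,\ x\in\R^d\}$. The limit is measurable with respect to $\bigcap_m\sigma(\mathcal H_m)$. By the Wiener chaos expansion, this equals $\sigma(\bigcap_m\mathcal H_m)$ up to null sets. View $\mathcal H_m$ as a subspace of $L^2(\R^d\times(0,1))$ and take Fourier transforms in space. For a.e.\ frequency $k$, an element of $\mathcal H_m$ is a multiple of $t^{(d-1)/2}\widehat{\mathfrak K}(tk)$ on $t\in(r_m,1)$. An element of the intersection is therefore such a multiple on all of $(0,1)$. These functions form the closed span of $h$.

\medskip\noindent\textit{Step 3: scaling.}
The metric $D_n^1(\cdot/2,\cdot/2)$ is $\frac12D_{n-1}$ evaluated at the rescaled noise. By Step 1 and Lemma~\ref{lem-weyl}, the ratio $\mathfrak a_{n-1}/(2\mathfrak a_n)$ converges, and \eqref{eqn-scaling} holds for $r=1/2$ with its limit as the constant. Since $\mathfrak a_n=2^{-(1-\xi Q)n+o(n)}$, this limit is $2^{-\xi Q}$.

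For general $r$, let $D'$ be the left side of \eqref{eqn-scaling}. It is local of infinite depth with respect to the rescaled noise. By the dyadic case, $r_j^{-\xi Q}(D')^j(r_j\cdot,r_j\cdot)$ has the law of $D'$, so $D'$ is a weak metric. Theorem~\ref{thm-unique} now gives \eqref{eqn-scaling} with some constant $c(r)$. The function $c$ is multiplicative. It is also continuous, being the unique median of $D'\acr\A$. Hence $c(r)=r^{\xi Q}$.
\end{proof}

\section{Proof of Theorem~\ref{thm-lattice}}\label{sec-lattice}

Write $D=D_h$. We use only that $D$ is a weak metric, that $D\acr\A$ has median $1$, and that $D^j(r_j\cdot,r_j\cdot)$ has the law of $r_j^{\xi Q}D$ for some $Q>\sqrt{2d}$. For $d=2$, the locality, Weyl scaling and coordinate change axioms of~\cite{GM} show that a constant multiple of the $\gamma$-LQG metric of $h$ has these properties, with $Q=2/\gamma+\gamma/2$. So the argument also proves the last assertion of the theorem.

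\subsection{Coupling with the white noise}

\begin{lem}\label{lem-couple}
There are $n_0\in\mathbb N$ and coefficients $\alpha:\Z^d\to\R$ with $\sum_{|z|>R}\alpha(z)^2=O(1/R)$ such that the following holds. Let $Z$ be the convolution of $\alpha$ with i.i.d.\ standard Gaussians independent of $W$. Then, modulo constants, $\eta$ has the law of $z\mapsto(\mathsf g+h_{n-n_0})(r_nz)+Z(z)$.
\end{lem}

\begin{proof}
Let $b=2^{n_0}$. Up to a common constant factor, $\eta$ has spectral density $\mu(k)^{-d/2}$, and $h_{-\infty,-n_0}$ has spectral density $|k|^{-d}\chi(b|k|)$ on $\R^d$. Here $\chi(s)$ is the proportion of $\int|\widehat{\mathfrak K}|^2$ carried by $\{|k|>s\}$. The function $\chi$ and its derivative decay rapidly, and $1-\chi(s)\asymp s^d\wedge1$. On $[-\pi,\pi]^d$, the difference of the two densities on the lattice is
\[
S(k)=\Big(\frac1{\mu(k)^{d/2}}-\frac1{|k|^d}\Big)+\frac{1-\chi(b|k|)}{|k|^d}-\sum_{z\in\Z^d\setminus\{0\}}\frac{\chi(b|k+2\pi z|)}{|k+2\pi z|^d}.
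\]
The first term is nonnegative, the second is bounded below uniformly in $b\ge1$, and the sum tends to zero uniformly as $b\to\infty$. So $S\ge0$ for large $n_0$. Moreover $S$ is periodic, with $S=O(|k|^{2-d})$ and $|\nabla S|=O(|k|^{1-d})$. Therefore
\[
\int\big(\sqrt{S(k+v)}-\sqrt{S(k)}\big)^2dk\le\int|S(k+v)-S(k)|\,dk=O(|v|).
\]
Let $\alpha$ be the suitably normalized Fourier coefficients of $\sqrt S$. The tail bound follows from Parseval's identity by averaging over $|v|\le1/R$.
\end{proof}

Let $[x]$ be the vertex of $r_n\Z^d$ nearest to $x$. Let $\bD_n$ be the metric on the corresponding grid with length element
\[
2^{n(1-\xi Q)}\exp\big(\xi h_{n-n_0}([x])+\xi Z(2^n[x])\big)\,|dx| .
\]
If $h_{n-n_0}$ is replaced by $h_{j,n-n_0}$ and space is dilated by $2^j$, the resulting metric has the law of $r_j^{\xi Q}\bD_{n-j}$.

Put $m=n-\lceil\sqrt n\rceil$. Define $\tD_n$ from $\bD_n$ by evaluating $h_m$ at $x$ instead of $[x]$, and setting $\alpha(z)=0$ for $|z|>2^{n-m-1}$. For large $n$, the metric $\tD_n$ is local of depth $m$. Both changes to the field have pointwise variance $O(2^{-\sqrt n})$. By Gaussian tail bounds and a union bound over the $O(2^{dn})$ cells in a bounded set, the ratio of the two length elements tends to $1$ in probability, locally uniformly. The same is true after removing $h_j$, uniformly in $j\le m$. Another union bound shows that, for bounded $F$ and $\zeta>0$, with probability tending to $1$,
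\begin{equation}\label{eqn-edge}
\text{every edge in $F$ has $\tD_n$-length at most }2^{-n(\xi Q-\xi\sqrt{2d}-\zeta)} .
\end{equation}

\subsection{Inductive argument}

Fix an even integer $\Lambda$ with $2/\Lambda<\min\{1,\xi(Q-\sqrt{2d})\}$, and let $p=p(\Lambda^2,0)$. Let $a_i$ be a $p/4$-quantile of $\bD_i\acr\A$, and let $b_i$ be a $(1-p/4)$-quantile of $\bD_i\arn\A$. For large $k$, put $N_k=\Lambda^k$ and $I_k=[N_k,2N_k)\cap\Z$. Let $A_k$ be the $(N_k/2)$th smallest of the numbers $a_i$, $i\in I_k$. Let $B_k$ be the maximum of $A_k$ and the $(N_k/2)$th smallest of the numbers $b_i$, $i\in I_k$. Given $n$, define $k=k(n)$ by $N_{k+1}\le n<N_{k+2}$.

\begin{lem}\label{lem-window}
There is a constant $C$ such that $a_n\ge A_k/C$ for large $n$, and $B_k^{-1}\tD_n\lesssim CD$.
\end{lem}

\begin{proof}
We use Lemma~\ref{lem-compare} at the scales $j=n-i$, $i\in I_k$. Thus $K=N_k$ and $J=n-2N_k+1\le\Lambda^2K$.

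For at least half of these scales, $a_i\ge A_k$. For those, $\tD_n^j\acr{\A_j(0)}\ge r_j^{\xi Q}A_k/2$ with probability at least $1-p/2$ when $n$ is large. So the hypothesis of Lemma~\ref{lem-compare} holds with the two metrics exchanged and $t=O(1/A_k)$. With probability tending to $1$, it follows that $D\acr\M\le O(1/A_k)\,\tD_n\acr\A$. This proves the first bound. Iterating it gives
\begin{equation}\label{eqn-poly}
A_{k+1}\ge A_k/C,\qquad B_k\ge A_k\ge n^{-O(1)}.
\end{equation}

For at least half of the scales, $b_i\le B_k$. So Lemma~\ref{lem-compare} also applies in the stated order, with $t=O(B_k)$. It remains to join $x$ and $y$ to arbitrary points of $\B_{5r_J}(x)$ and $\B_{5r_J}(y)$. This takes $O(2^{2n/\Lambda})$ edges. By \eqref{eqn-edge} and the choice of $\Lambda$, their total length is exponentially small in $n$. By \eqref{eqn-poly}, it is $o(B_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lattice}]
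\textit{Step 1: the ratio $B_k/A_k$ is bounded.}
By Lemma~\ref{lem-window} and Proposition~\ref{prop-rigid}, every subsequence has a further one along which
\begin{equation}\label{eqn-sub}
cD\lesssim B_k^{-1}\tD_n\lesssim cD\qquad\text{for some }c\in[0,C].
\end{equation}
Along it, $\liminf a_n/B_k\ge c/C'$ and $\limsup b_n/B_k\le cC'$, where $C'\ge1$ depends only on $p$ and the law of $D$. Hence $b_n\le(C')^2a_n+o(B_k)$ along the full sequence. Apply this to the $N_{k+1}/2$ indices $n\in I_{k+1}$ with the smallest $a_n$. Using \eqref{eqn-poly}, we get
\[
\frac{B_{k+1}}{A_{k+1}}\le(C')^2+o_k(1)\,\frac{B_k}{A_k}.
\]
So $B_k/A_k$ is bounded.

\medskip\noindent\textit{Step 2: convergence of $\tD_n$.}
By Step 1 and Lemma~\ref{lem-window}, $a_n/B_k$ is bounded away from zero. So $c>0$ in \eqref{eqn-sub}. Let $\mathfrak m_n$ be a median of $\tD_n\acr\A$. Since $D\acr\A$ has the unique median $1$, we conclude that $\mathfrak m_n^{-1}\tD_n\to D$ in probability, and that $\mathfrak m_n\asymp B_k$. Also \eqref{eqn-sub} gives $B_{k+1}=O(B_k)$. Together with \eqref{eqn-poly}, this shows that $\mathfrak m_n=n^{O(1)}$.

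\medskip\noindent\textit{Step 3: return to $\eta_n$.}
Use the coupling of Lemma~\ref{lem-couple} and set $\mathfrak b_n:=2^{n\xi Q}\mathfrak m_n$. For vertices $x,y$,
\[
\mathfrak b_n^{-1}D_n^\Z(2^nx,2^ny)=\mathfrak m_n^{-1}(e^{\xi g_n}\cdot\tD_n)(x,y)+\frac{e^{\xi\eta_n(2^nx)}+e^{\xi\eta_n(2^ny)}}{2\mathfrak b_n}.
\]
Here $g_n$ is the sum of $\mathsf g([\cdot])$, the two vanishing changes made in defining $\tD_n$, and the constant which recenters $\eta_n$. That constant tends to zero in probability. Indeed, the lattice average of $Z$ has vanishing variance, and that of $h_{j,n-n_0}$ has variance $O(2^{-dj})$. For fixed $j$, the lattice average of $\mathsf g+h_j$ is a Riemann sum. Thus $g_n\to\mathsf g$ locally uniformly in probability. The last term in the display vanishes by \eqref{eqn-edge}.

It remains, in view of Lemma~\ref{lem-weyl}, to check that $e^{\xi\mathsf g}\cdot D$ is proper. By scaling, its distance across $2^i\A$ equals $2^{i\xi Q}e^{\xi(\mathsf g(0)-h_{-i,0}(0))}$ times a positive random variable whose law does not depend on $i$. Since $h_{-i,0}(0)$ has variance $i\log2$, this distance tends to infinity in probability. The distance from $0$ to $\partial\B_R$ increases with $R$, so it tends to infinity a.s.
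\end{proof}

\end{document}
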